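\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defi}[prop]{Definition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{ques}[prop]{Question}
\newtheorem{theoi}{Theorem}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\X}{\mathcal X}
\newcommand{\cO}{\mathcal O}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cE}{\mathcal E}
\newenvironment{prv}{Proof:}{$\Box$\medskip}

\begin{document}

\title[Entire curves and fundamental groups]{Entire curves and fundamental groups of Shafarevich dimension two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Campana conjectured that a projective manifold with a Zariski dense entire curve has a virtually abelian fundamental group. We prove this, with no linearity assumption, for manifolds of any dimension whose Shafarevich dimension is at most two. It follows that the conjecture holds for every threefold which is not of general type. The main step is the algebraic degeneracy of entire curves in orbifold surfaces of general type whose fundamental group is generically large and not virtually nilpotent.
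\end{abstract}

\maketitle

Let $X$ be a complex projective manifold with a Zariski dense holomorphic map $\C\to X$. A conjecture of Campana \cite[\S 9]{Cam2} predicts that $\pi_1(X)$ is virtually abelian. Yamanoi \cite{Yam} proved that every representation $\pi_1(X)\to GL_N(\C)$ has virtually abelian image; see \cite{CDY} for the quasi-projective case. Linear methods cannot reach all fundamental groups, since there are infinite projective groups with no nontrivial linear representation \cite{HW}.

Let $\Gamma$ be a quotient of $\pi_1(X)$. Campana \cite{Cam1} and Koll\'ar \cite{Kol1} attach to it a rational fibration of $X$, the $\Gamma$-reduction. It contracts an irreducible subvariety through a very general point exactly when the fundamental group of its normalization has finite image in $\Gamma$. The dimension of its base is the {\em $\Gamma$-dimension} of $X$. For $\Gamma=\pi_1(X)$ this is the Shafarevich dimension.

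\begin{theoi}\label{A}
Let $X$ be a projective manifold with a Zariski dense entire curve, and let $\Gamma$ be a quotient of $\pi_1(X)$. If the $\Gamma$-dimension of $X$ is at most $2$, then $\Gamma$ is virtually abelian.
\end{theoi}

\begin{theoi}\label{B}
A smooth projective threefold with a Zariski dense entire curve has a virtually abelian fundamental group, except possibly when it is of general type and has Shafarevich dimension $3$.
\end{theoi}

We do not prove the conjecture in Shafarevich dimension $\ge3$.

The closest earlier work is the recent preprint of Guo, Hou and Xie \cite{GHX} on the Green--Griffiths--Lang conjecture for smooth surfaces and log surfaces. Together with classification and \cite{Yam}, it yields Theorem \ref{A} when $X$ is a surface, or when $\Gamma$ is virtually torsion free. In general, however, the base of the $\Gamma$-reduction is an orbifold. Such an orbifold may have no finite \'etale covering by a manifold (compare \cite[Prop. 1.10]{Eys} and \cite{HW}), and an entire curve need not lift to a ramified covering. The following statement covers these orbifolds. Its proof is independent of \cite{GHX}.

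\begin{theoi}\label{C}
Let a group $\Gamma$ act holomorphically, effectively and properly discontinuously on a connected smooth complex surface $W$, with projective quotient. Assume that a very general point of $W$ lies on no compact curve, that the orbifold $[W/\Gamma]$ is of general type, and that $\Gamma$ is not virtually nilpotent. Then no entire curve in $W$ has Zariski dense image in $W/\Gamma$.
\end{theoi}

The first section reduces the problem to minimal orbifolds. The second studies $L^2$ sections on $(W\times W)/\Gamma$ vanishing to high order along the diagonal. The use of such sections goes back to Napier and Ramachandran \cite{NR} and Takayama \cite{Tak}. We show that their leading terms provide many twisted symmetric differentials, unless the structure theory of approximate groups \cite{BGT} forces $\Gamma$ to be virtually nilpotent. The third section deduces that the cotangent bundle is either big, or nef with $c_1^2=c_2$. In the first case one concludes as Bogomolov \cite{Bog} and McQuillan \cite{McQ} do. The second case is treated in the fourth section with $2$-jets, in the manner of Demailly and El Goul \cite{DEG}. The last section lists some open questions.

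\section{Orbifold models of the $\Gamma$-reduction}

\subsection{Large orbifold surfaces}\label{conv}

\begin{defi}
A large orbifold surface is a quotient stack $\X=[W/\Gamma]$, where $W$ is a connected smooth complex surface whose very general point lies on no compact curve, $\Gamma$ acts effectively and properly discontinuously, and $Y=W/\Gamma$ is projective.
\end{defi}

Then $W$ is not compact and $\Gamma$ is finitely generated. We write $\Omega$ for the cotangent bundle of $\X$ and $K=\det\Omega$. Thus $K=K_Y+D$, where $D=\sum(1-1/m_i)D_i$ is the branch divisor, and $(Y,D)$ is klt. Conversely, a klt surface germ with coefficients of this form is the quotient of $(\C^2,0)$ by a finite linear group, with its branch divisor. For these facts, and for the minimal model program and abundance for surface pairs, see \cite{FA,Kol2}.

We fix a finite surjective, hence flat, morphism $V\to\X$ from a connected smooth projective surface \cite[Thm. 2.1]{KV}. The pull-back of $\Omega$ to $V$ is denoted by $E$. Pull-backs of line bundles and of numerical classes are often left implicit. Projective bundles parametrize quotients.

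If $K$ is nef, the generic semipositivity theorem of Miyaoka, in the orbifold form of \cite[Thm. 2.1]{CP}, says that every quotient of $E$ has nonnegative degree with respect to any ample class of $Y$. This property is preserved by symmetric powers and by generically finite pull-back. Passing to limits of ample classes, we obtain:

\begin{lem}\label{miy}
Assume $K$ is nef. Let $S\to\X$ be a generically finite morphism from a smooth projective surface and $M$ a line bundle on $S$. If $\mathrm{Hom}_S(S^k\Omega,M)\neq0$, then $M\cdot H\ge0$ for every nef class $H$ on $Y$.
\end{lem}

\subsection{Construction of the model}

\begin{lem}\label{model}
Let $X$ be a projective manifold with a Zariski dense entire curve, and let $\Gamma$ be a quotient of $\pi_1(X)$, of $\Gamma$-dimension $d$. Then $\Gamma$ acts properly discontinuously, with projective quotient, on a connected $d$-dimensional manifold $W$ whose very general point lies on no compact curve. Moreover, $W$ carries an entire curve with Zariski dense image in $W/\Gamma$.
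\end{lem}

\begin{prv}
Modifications of $X$ affect neither $\pi_1(X)$ nor the hypothesis. So we may assume that the $\Gamma$-reduction is a morphism $g:X\to Y_0$ onto a projective manifold, smooth outside a simple normal crossing divisor.

Let $U\subset Y_0$ be a small polydisc adapted to this divisor and $U^\circ$ the complement of the divisor in $U$. The group $\pi_1(g^{-1}U^\circ)$ surjects onto $\pi_1(g^{-1}U)$. It is an extension of the abelian group $\pi_1(U^\circ)$ by a quotient of the group of the fibre, which has finite image in $\Gamma$. A power of each meridian of $U^\circ$ lifts to a meridian of a divisor of $X$, which is trivial in $\Gamma$. Hence $\pi_1(g^{-1}U)$ has finite image in $\Gamma$.

Let $\tilde X\to X$ be the covering with group $\Gamma$. Over $U$ it is a disjoint union of finite coverings of $g^{-1}U$. Their Stein factorizations glue to a proper map $\tilde X\to W_0$ onto a normal space, on which $\Gamma$ acts properly discontinuously with quotient $Y_0$. As in \cite[Prop. 1.16]{Eys}, let $W\to W_0$ be a canonical resolution; it is $\Gamma$-equivariant and projective. A compact curve through a very general point of $W$ would give a compact subvariety of $\tilde X$ contradicting the definition of $g$. The entire curve lifts to $\tilde X$, maps to $W_0$, and lifts to $W$.
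\end{prv}

The kernel of this action is finite. When $d=2$, dividing $\Gamma$ by it gives a large orbifold surface.

\subsection{Minimal models}

\begin{lem}\label{mmp}
Let $[W/\Gamma]$ be a large orbifold surface. There is a proper equivariant modification $W\to W'$ such that $[W'/\Gamma]$ is a large orbifold surface with nef canonical bundle. If $K$ is nef and big and $W$ has no compact curve, then $K$ is ample.
\end{lem}

\begin{prv}
Suppose that a curve $C\subset Y$ is contracted to a klt point. The orbifold fundamental group of a punctured neighbourhood of this point is finite. So the preimage of $C$ in $W$ is a disjoint union of compact negative definite curves. Applied to the canonical model, this proves the second assertion.

If $K\cdot C<0$, the components of this preimage are $(-1)$-curves, and they are disjoint by negative definiteness. Thus every birational step of the minimal model program for $(Y,D)$ lifts to a smooth equivariant blow-down of $W$.

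It remains to exclude Mori fibre spaces. Over a curve, the general fibre has a finite orbifold fundamental group, so compact curves would cover a dense open subset of $W$. Over a point, the orbifold has a K\"ahler metric of positive Ricci curvature by Yau's theorem, and $W$ would be compact by Myers' theorem.
\end{prv}

\section{$L^2$ sections vanishing along the diagonal}

\subsection{The space $Z$}
Let $\X=[W/\Gamma]$ be a large orbifold surface. Put $Z=[W\times W/\Gamma]$, for the diagonal action. It has two projections $p,q:Z\to\X$, with fibre $W$, and $(p,q)$ is a covering of $\X\times\X$. The diagonal $\Delta\simeq\X$ is compact and has conormal bundle $\Omega$.

\begin{lem}\label{compact}
Let $S\subset Z$ be an irreducible compact analytic subset of dimension $\ge2$. Then $\dim S=2$. Either both $p$ and $q$ are generically finite on $S$, or $p(S)$ is the image of a compact curve of $W$.
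\end{lem}

\begin{prv}
The fibres of $p|_S$ and $q|_S$ are compact analytic subsets of $W$, so they have dimension $\le1$. If the general fibre of $p|_S$ is a curve, these curves sweep out $q(S)$. Hence $\dim q(S)\le1$. Then $\dim S=2$, and the fibres of $q|_S$ are compact curves sweeping out $p(S)$. The same argument applies with $p$ and $q$ exchanged.
\end{prv}

In the first case we call $S$ {\em dominant}.

Let $L$ be the pull-back of a sufficiently high power of an ample bundle on $Y$. Give it a smooth metric whose curvature is an orbifold K\"ahler form $\omega$. Let $\cH$ be the Hilbert space of $L^2$ holomorphic sections of $\cL=p^*L\otimes q^*L$ on $Z$. We also view them as invariant sections on $W\times W$. By the mean value inequality, $\sup|T|\le C_0\|T\|$ for $T\in\cH$.

\begin{lem}\label{peak}
There is $c_0>0$ such that evaluation at any point of $Z$ has norm $\ge c_0$ on $\cH$. If $(T_i)$ is an orthonormal basis of a closed subspace of finite codimension, then $\sum|T_i|^2\le C_0^2$ everywhere, and $\sum|T_i|^2\ge c_0^2/2$ outside a compact set. The same holds for $L^2$ sections of $L$ on $W$.
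\end{lem}

\begin{prv}
The first assertion is the usual construction of peak sections with H\"ormander's estimates. The constants are uniform, because $Z$ is covered by charts modelled on finitely many charts of $\X\times\X$. In a chart with finite group $\Phi$, one uses a cut-off of the invariant weight $4\sum_{g\in\Phi}\log|w-gz|^2$. For the second assertion, the finitely many sections of an orthonormal basis of the orthogonal complement tend to $0$ at infinity, by the mean value inequality.
\end{prv}

Let $\cH_k\subset\cH$ consist of the sections vanishing to order $\ge k$ along $\Delta$. Taking leading terms gives an inclusion
$$\Lambda_k:=\cH_k/\cH_{k+1}\subset H^0(\X,S^k\Omega\otimes L^2).$$
In particular $\cH_k$ has finite codimension, which we denote by $Q(k)$.

\subsection{A growth criterion for virtual nilpotency}

\begin{prop}\label{growth}
If $\Gamma$ is not virtually nilpotent, then $Q(k)/k^2\to\infty$. In particular, $\dim\Lambda_k/k$ is unbounded.
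\end{prop}

\begin{prv}
Fix a measurable fundamental domain in $W$ whose closure lies in a relatively compact connected open set $U$. Fix $x_0\in U$ lying on no compact curve, and a small $\delta>0$. The constants $c,C,\varepsilon$ below do not depend on $k$.

Let $\mathcal A$ be the Banach space of bounded holomorphic sections of $L$ on $W$, and $\mathcal A_k$ the subspace of those vanishing to order $\ge k$ at $x_0$. Put
$$\psi=\log\sup\{|s|^2:\ s\in\mathcal A_k,\ \|s\|_\infty\le1\},\qquad
B=\{\gamma\in\Gamma:\ e^\psi\le\delta^2\text{ on }\gamma U\}.$$
The function $\psi\le0$ is $\omega$-plurisubharmonic. The set $B$ is finite by Lemma \ref{peak}. By Montel's theorem, it contains any given finite subset of $\Gamma$ when $k$ is large.

\smallskip\noindent{\em Step 1: $|B^{-1}B|\le C\,Q(2k)$.}
Let $y\in BU$. Evaluation at $y$ has norm $\le\delta$ on $\mathcal A_k$. By Hahn--Banach, it is within distance $\delta$ of a functional $\ell_y$ on $\mathcal A$ which depends only on the $(k-1)$-jet at $x_0$.

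Let $T\in\cH_{2k}$ have norm $1$. The section $x\mapsto\ell_y(T(x,\cdot))$ belongs to $\mathcal A_k$ and has norm $\le(1+\delta)C_0$. Hence
$$|T(x,y)|\le\delta(1+\delta)C_0+\delta C_0\le c_0/2\qquad\text{for }x,y\in BU,$$
provided $\delta$ was chosen small enough. So an orthonormal basis of $\cH_{2k}^\perp$ satisfies $\sum|T_i|^2\ge3c_0^2/4$ on the image of $BU\times BU$ in $Z$. This image has volume $\ge c|B^{-1}B|$, and integration gives the claim.

\smallskip\noindent{\em Step 2: $|B|\ge ck^2$ for large $k$.}
For $\gamma\notin B$ we have $\sup_U\psi\circ\gamma\ge2\log\delta$. These functions, for all $k$ and $\gamma$, form a relatively compact family in $L^1_{loc}(W)$. By Skoda's uniform integrability theorem, there is $\varepsilon\in(0,1)$ such that the integral of $e^{-\varepsilon\psi}$ over the $1$-neighbourhood of $\gamma U$ is at most $C$.

Fix $m$ large, independently of $k$. Given $y\notin BU$, solve $\bar\partial$ in $L^m$ with the weight $\varepsilon\psi$ plus a cut-off of $2\log|w-y|^2$. This yields a holomorphic section $s$ with
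$$|s(y)|=1,\qquad\int_W|s|^2\le\int_W|s|^2e^{-\varepsilon\psi}\le C.$$
Near $x_0$ we have $\psi\le k\log|w-x_0|^2+O(1)$. So $s$ vanishes at $x_0$ to order at least $k'=\lfloor\varepsilon k\rfloor-1$.

Let $\psi'=\log\sum|s_i|^2$, for an orthonormal basis of the $L^2$ sections of $L^m$ vanishing to order $\ge k'$ at $x_0$. Then $\psi'\le C$ everywhere and $\psi'\ge-C$ outside $BU$. The poles of $\psi'$ thus form a compact analytic set, and $x_0$ is an isolated pole.

An equivariant partition of unity gives a function $0\le\chi\le1$, equal to $1$ near $\overline{BU}$, with $C^2$ norm $\le C$ and support of volume $\le C|B|$. Define $\Psi=\psi'$ near $\overline{BU}$ and $\Psi=\max(\psi',(C+1)(1-2\chi))$ elsewhere. Then $\Psi$ is constant outside the support of $\chi$, and $dd^c\Psi\ge-C_1\omega$ with $C_1$ independent of $k$. By Stokes' formula, for every large $t$,
$$\int_{\mathrm{supp}\,\chi}\big(C_1\omega+dd^c\max(\Psi,-t)\big)^2=\int_{\mathrm{supp}\,\chi}(C_1\omega)^2\le C|B|.$$
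For large $t$, the part of this mass in a small ball around $x_0$ equals the mass of $(C_1\omega+dd^c\Psi)^2$ there. Since the pole is isolated, Demailly's inequality between Monge--Amp\`ere masses and Lelong numbers \cite[Ch. III]{Dem1} bounds it below by $ck'^2$.

\smallskip\noindent{\em Step 3.}
Suppose $Q(2k)\le Ck^2$ for infinitely many $k$. For these $k$ we have $|B^{-1}B|\le C|B|$. By \cite[Thm. 4.6]{Tao}, $B^{-1}$ is covered by boundedly many left translates of an approximate group with bounded constant. By \cite[Thm. 1.6]{BGT}, such an approximate group is covered by boundedly many left cosets of a finite-by-nilpotent subgroup $\Gamma_0$.

So $B^{-1}$ meets at most $n$ left cosets of $\Gamma_0$, with $n$ independent of $k$. For large $k$ it contains the ball of radius $n$ of a word metric. This ball meets more than $n$ cosets of any subgroup of index $>n$. Hence $\Gamma_0$ has finite index, and $\Gamma$ is virtually nilpotent.
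\end{prv}

\section{Positivity of the cotangent bundle}

\begin{theo}\label{pos}
Let $\X=[W/\Gamma]$ be a large orbifold surface with $K$ nef and big and $\Gamma$ not virtually nilpotent. If $\Omega$ is not big, then $K$ is ample, $\Omega$ is nef, and $c_1^2=c_2$.
\end{theo}

We keep these hypotheses throughout the section, and assume that $\Omega$ is not big. This means that the tautological class $\xi$ of $P=\PP(\Omega)$ is not big.

\subsection{A nef class}
There is a nonzero real curve class $\tau$ on the moduli space of $P$ which is nonnegative on effective divisors and satisfies $\xi\cdot\tau\le0$. Its image $\alpha$ in $Y$ is nef. It is nonzero, since otherwise $\tau$ would be a positive multiple of the class of a fibre. Let $S\to\X$ be generically finite, with $S$ a smooth projective surface. Pushing divisors forward to $P$ gives
\begin{equation}\label{star}
H^0(S,S^k\Omega\otimes M)\neq0\ \Longrightarrow\ M\cdot\alpha\ge0 .
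\end{equation}

\begin{lem}
One has $\alpha^2>0$.
\end{lem}

\begin{prv}
Suppose $\alpha^2=0$. By the Hodge index theorem, $K\cdot\alpha>0$. Choose $t$ large, then a rational class $M$ close to $t\alpha$ with $M\cdot\alpha<0$. We can arrange that $M\cdot K>0$ and
$$(\xi+M)^3=c_1^2-c_2+3K\cdot M+3M^2>0.$$
For large divisible $k$, Riemann--Roch gives $\chi(V,S^kE(kM))>0$. Serre duality and Lemma \ref{miy} give $H^2(V,S^kE(kM))=0$. So there is a nonzero section, contradicting (\ref{star}).
\end{prv}

Call a curve {\em null} if $\alpha$ has degree $0$ on it. On any smooth projective surface generically finite over $Y$, the null curves are finite in number and form a negative definite configuration. They can therefore be contracted analytically. By extension of reflexive sheaves on the contraction, a section of a vector bundle on their complement is meromorphic along them.

\subsection{Compact subvarieties and null curves}

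\begin{prop}\label{null}
An irreducible curve $C\subset Y$ is null in each of the following cases:
\begin{enumerate}
\item[(a)] $C$ is the image of a compact curve of $W$;
\item[(b)] viewed in $\Delta$, it lies on a dominant compact surface $S\neq\Delta$ of $Z$.
\end{enumerate}
\end{prop}

\begin{prv}
Suppose $C\cdot\alpha>0$. Take coordinates $(z,x)$ at a general point of a component $\tilde C\subset W$ of the preimage of $C$, with $\tilde C=\{x=0\}$. If $\eta\in\Lambda_k$ is divisible by $x^r$, call $(x^{-r}\eta)|_{x=0}$ its $r$-th coefficient.

\smallskip\noindent{\em Claim.} For every $r$ there is $\rho$, independent of $k$, such that the $r$-th coefficients span a subspace of dimension $\le\rho$ of $S^k\Omega$ at a general point of $\tilde C$.
\smallskip

Assume the claim. Let $C'\subset V$ be a curve over $C$. On its normalization, embed $E$ in a sum of copies of one line bundle $M$. The $r$-th coefficients are then sections of a sum of copies of $M^k$, with a twist independent of $k$. By the claim they project injectively to $\rho$ of the summands. So, for fixed $r$, they form a space of dimension $O(k)$. By Proposition \ref{growth}, for every $t$ some $\Lambda_k$ contains a nonzero element divisible by $x^t$. Then (\ref{star}) gives $(2L-tC')\cdot\alpha\ge0$ for all $t$, a contradiction.

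\smallskip\noindent{\em Proof of the claim in case (a).}
Let $t=r+1$, and let $(a_i)$ be a basis of the finite-dimensional space $H^0(t\tilde C,L)$. For some $c$, the $c$-jets of the $a_i$ are independent at every point of a nonempty open subset of $\tilde C$. The restriction of $T\in\cH_k$ to $t\tilde C\times W$ has the form $\sum a_i\otimes s_i$. At each point $w$ of this open subset, $s_i$ is a linear combination of derivatives of $T$ of order $\le c$ in the first variable, taken at $w$. Hence $s_i$ vanishes to order $\ge k-c$ at $w$.

Denoting the coordinates of the second factor by $(z',x')$, we get
$$T\in(x^t,x'^{\,k-c})\subset(x^t,(x'-x)^{k-c-t}).$$
Modulo $x^t$, the leading term of $T$ is thus divisible by $dx^{k-c-t}$. We may take $\rho=c+t+1$.

\smallskip\noindent{\em Proof of the claim in case (b).}
Let $0\neq T\in\cH_k$ have order $i\le k$ along $S$. Since $q|_S$ is generically \'etale, the derivative of order $i$ of $T$ in the first variable is a nonzero section of $S^ip^*\Omega\otimes\cL$ on $S$. It vanishes to order $\ge k-i$ along $\Delta$. Pull it back to a fixed smooth projective surface generically finite over $S$, and let $R$ be a curve of that surface dominating $C\subset\Delta$. By (\ref{star}),
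$$(k-i)\,R\cdot p^*\alpha\le\cL\cdot p^*\alpha .$$
So there is $c$ such that every $T\in\cH_k$ vanishes to order $\ge k-c$ along $S$.

Parametrize a branch of $S$ at a general point of $C$ by $(z,s)\mapsto(\sigma,\sigma+s^ew)$. Here $\sigma$ and $w$ are holomorphic in $(z,s)$, the vector $w$ does not vanish, $e\ge1$, and $x\circ\sigma$ is $s^{e'}$ times a unit. Complete $w$ to a holomorphic frame $(w,w')$ and expand
$$T(\sigma,\sigma+h_1w+h_2w')=\sum_bh_2^b\,g_b(z,s,h_1).$$
For $b\le k-c$, the function $g_b$ is divisible by $h_1^{k-b}$ and by $(h_1-s^e)^{k-c-b}$, hence by their product. So the coefficient of $h_1^{k-b}h_2^b$ is divisible by $s^{k-c-b}$. Only the monomials with $k-c-b\le re'$ can therefore occur in an $r$-th coefficient. We may take $\rho=c+re'+1$.
\end{prv}

\begin{coro}\label{etale}
Let $S\subset Z$ be a finite union of dominant compact surfaces. Then $q|_S$ is \'etale outside the preimage under $p$ of the null curves and of a finite set.
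\end{coro}

\begin{prv}
Suppose $q|_S$ is not \'etale along a curve $R$, and $p(R)$ is a curve which is not null. By Proposition \ref{null}(a), $R$ is not contained in a fibre of $q$. Let $\tilde S\subset W\times W$ be the preimage of $S$. The second projection $\tilde S\to W$ is proper, and it is finite of local degree $\ge2$ at a general point $(x,y)$ over $R$. Hence
$$\{(x_1,x_2,y'):\ (x_1,y')\in\tilde S,\ (x_2,y')\in\tilde S\}$$
has a component through $(x,x,y)$ which dominates a component of $\tilde S$ and is not contained in $\{x_1=x_2\}$. The displayed set is compact modulo $\Gamma$. Forgetting $y'$ therefore maps this component onto one of finitely many dominant compact surfaces of $Z$ other than $\Delta$. One of these surfaces contains $p(R)\subset\Delta$, contradicting Proposition \ref{null}(b).
\end{prv}

\subsection{Symmetric differentials with poles along null curves}
Let $G\subset V$ be the sum of the null curves, and $\mu:V\to V_*$ its contraction. The next lemma measures a local contribution of the kind used by Bogomolov and de Oliveira \cite{BdO} for nodes.

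\begin{lem}\label{local}
Assume $G\neq0$, and let $N$ be a line bundle on $V$. There are an integer $c$ and a number $c'>0$ such that, for large $i$,
$$\ell_i:=\mathrm{length}\ \mu_*(S^iE\otimes N(ciG))\big/\mu_*(S^iE\otimes N)\ \ge\ c'i^3 .$$
\end{lem}

\begin{prv}
{\em Step 1.} We find a section $\eta$ of some $S^dE$, defined near a connected component of $G$ and holomorphic off $G$, which has a pole. It suffices to do this on $\X$.

Contract a connected component of the union of the null curves of $Y$ to a normal germ $(Y_*,o)$, and let $D_*$ be the image of $D$. On a log resolution, take as boundary the strict transform of $D_*$ plus the reduced exceptional divisor. Run the minimal model program over $Y_*$. It ends with a dlt pair $(Y',D'+R)$, where $R$ is the reduced exceptional divisor and $K_{Y'}+D'+R$ is relatively nef.

Suppose $R=0$. Then $(Y_*,D_*)$ is klt, so it is the quotient of $\C^2_{u,v}$ by a finite group $\Phi$. Near a general point of a curve $\{x=0\}\subset W$ lying over $o$, the functions $u,v$ are Puiseux series in $x$. Let $a>0$ be the smaller of their orders. The form $du\wedge dv$ has order $\ge2a-1$. Its order is also $\le0$, by the negativity lemma, because $K$ is nef. Hence $a<1$. For a general linear form $\lambda$, the invariant differential $\eta=\prod_{g\in\Phi}d(g^*\lambda)$ has a pole, since its coefficient of $dx^{|\Phi|}$ has order $|\Phi|(a-1)$.

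Suppose $R\neq0$. On the orbifold attached to the klt pair $(Y',D')$, the divisor $R$ has simple normal crossings. The restriction of $\Omega(\log R)$ to a component $R_0$ is an extension of $\cO$ by a line bundle of degree $(K_{Y'}+D'+R)\cdot R_0\ge0$. So it is nef. Choose an effective exceptional divisor $F$ with $-F$ relatively ample. Then $\Omega(\log R)$, twisted by $-\varepsilon F$, is relatively ample for every rational $\varepsilon>0$.

Let $x$ be an equation of $R_0$ at a general point. For divisible $d$, we get a section $\eta$ of $S^d\Omega(\log R)$ whose coefficient of $(dx/x)^d$ has order exactly $\varepsilon d\,\mathrm{mult}_{R_0}F$. Let $n$ be a common multiple of the orders of the isotropy groups of $\X$. An arc transverse to $R_0$ lifts to $\X$ after the base change $x=s^n$. If $n\varepsilon\,\mathrm{mult}_{R_0}F<1$, then $\eta$ has a pole on the lifted arc. So $\eta$ is not holomorphic on $\X$.

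\smallskip\noindent{\em Step 2.} Let $\eta$ have a pole along $C\subset G$, and let $c$ bound the orders of all its poles. We work over a Stein neighbourhood of $\mu(C)$. Choose an effective exceptional divisor $F$ on $V$ such that $\cO(-F)$ is relatively ample and both $\cO(-F)$ and $E(-F)$ are generated by sections. Put $a=\mathrm{mult}_CF$.

Take sections $g_1,g_2$ of $\cO(-F)$ with nonconstant ratio on $C$, sections $\theta_1,\theta_2$ of $E(-F)$ independent at a general point of $C$, and a nonzero section $\nu$ of $N$. Write $i=dn+e$ with $\varepsilon i\le e<\varepsilon i+d$, and consider the sections
$$\nu\,\eta^n\,g_1^rg_2^s\,\theta_1^b\theta_2^{e-b},\qquad r+s\le\varepsilon i,\quad0\le b\le e,$$
of $S^iE\otimes N(ciG)$. For fixed $r+s$, their initial terms along $C$ are linearly independent. So any nontrivial linear combination has order at most $\mathrm{ord}_C\nu-n+a(\varepsilon i+e)$ along $C$. This is negative if $\varepsilon$ is small and $i$ is large. Hence $\ell_i\ge\varepsilon^3i^3/2$.
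\end{prv}

\subsection{An inequality of Euler characteristics}
Let $Z_V$ be the pull-back of $p:Z\to\X$ to $V$. It is a manifold, fibred over $V$ with fibre $W$. The diagonal becomes a section with conormal bundle $E$; let $I$ be its ideal. Fix an ample bundle $A$ on $V$ and put
$$\cN=K_{Z_V}\otimes\cL\otimes p^*A\otimes q^*L .$$
Its restriction to the section is $N=K_V+K+3L+A$.

Fix $j\ge1$. Let $\varphi=\log\sum|T_i|^2$, for an orthonormal basis of $\cH_{j+1}$, and let $\cJ$ be the multiplier ideal of $\varphi$ on $Z_V$. Since the diagonal has codimension $2$, we have $\cJ\subset I^j$. By Lemma \ref{peak}, the poles of $\varphi$ form a compact analytic set $\Sigma$, and $\varphi$ is bounded outside any neighbourhood of $\Sigma$.

\begin{lem}\label{van}
One has $H^1(Z_V,\cN\otimes\cO/\cJ)=0$.
\end{lem}

\begin{prv}
The curvature of $p^*A\otimes q^*L$ is a complete K\"ahler form on $Z_V$. Consider the complex of $\cN$-valued $(0,\bullet)$-forms $v$ with $v$ and $\bar\partial v$ in $L^2$, and its subcomplex defined by the weight $e^{-\varphi}$. Both are exact in positive degrees, by the H\"ormander--Demailly estimates \cite[Ch. VIII]{Dem1}.

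Their local versions are fine resolutions of $\cN$ and $\cN\otimes\cJ$. The quotient of these is a fine resolution of $\cN\otimes\cO/\cJ$, supported on $\Sigma$. Multiplication by a cut-off function equal to $1$ near $\Sigma$ shows that its complex of global sections is the quotient of the two global $L^2$ complexes. So this complex is exact in positive degrees.
\end{prv}

\begin{prop}\label{euler}
There is no null curve. Moreover $c_1^2=c_2$, and $h^1(V,S^iE\otimes N)=O(i^2)$.
\end{prop}

\begin{prv}
For $0\le i\le j$, define the coherent sheaf $\mathcal F^i=(\mu p)_*(\cN\otimes I^i/\cJ)$ on $V_*$. Lemma \ref{van} and the Leray spectral sequence give $H^1(V_*,\mathcal F^0)=0$.

Let $V^\circ$ be the complement of $G$ and of a large enough finite set. By Lemma \ref{compact} and Proposition \ref{null}(a), the map $p:\Sigma\to V$ is finite over $V^\circ$. Hence, for $i<j$, the injection
$$\mathcal F^i/\mathcal F^{i+1}\hookrightarrow\mu_*(S^iE\otimes N)$$
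has a cokernel of finite length.

We claim that $H^2(V_*,\mathcal F^j)=0$. Otherwise Serre duality on the normal surface $V_*$ gives a nonzero map
$$p_*(\cN\otimes I^j/\cJ)\to K_V\quad\text{over }V^\circ.$$
Over $V^\circ$, the two-dimensional part of $\Sigma$ is the flat pull-back $S_V$ of a union $S$ of dominant compact surfaces of $Z$. By Corollary \ref{etale}, these surfaces are smooth and disjoint there, and their conormal bundle is $p^*\Omega$. So $S_V$ is a reduced local complete intersection, with conormal bundle $p^*E$ and dualizing sheaf $K_{Z_V}\otimes p^*K^{-1}$.

The map above kills every subsheaf supported in dimension $\le1$. Modulo such subsheaves, $I^j/\cJ$ is a direct sum indexed by the components of $S$. Each summand has a finite filtration whose graded pieces are quotients of symmetric powers of the conormal bundle. Take the last step of such a filtration on which the map is nonzero. By duality for the finite map $p$, we get a nonzero map
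$$S^lp^*E\longrightarrow(p^*K\otimes\cL\otimes p^*A\otimes q^*L)^{-1}$$
on a component of $S_V$, over $V^\circ$, for some $l\ge0$.

This component is finite over $V\times Y$, hence projective. On a resolution of it, the map is meromorphic, with poles along null curves only. Its target has negative degree with respect to $p^*\alpha$. This contradicts Lemma \ref{miy} and proves the claim.

It follows that $H^1(V_*,\mathcal F^0/\mathcal F^j)=0$, whence
\begin{equation}\label{chi}
\sum_{i<j}\chi(V_*,\mathcal F^i/\mathcal F^{i+1})\ge0 .
\end{equation}

Put $\cE_i=\mu_*(S^iE\otimes N(ciG))$, with $c$ as in Lemma \ref{local} if $G\neq0$. Since $(K_V-N)\cdot\alpha<0$, Serre duality and Lemma \ref{miy} give $H^2(V_*,\cE_i)=0$. Choose a smooth curve in $|tA|$ with $(N-tA)\cdot\alpha<0$. By (\ref{star}), restriction to this curve is injective on $H^0(\cE_i)$. Hence $h^0(\cE_i)=O(i^2)$. Now (\ref{chi}) gives
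$$\sum_{i<j}\ell_i\le\sum_{i<j}\chi(\cE_i)\le\sum_{i<j}h^0(\cE_i)=O(j^3).$$
By Lemma \ref{local}, this forces $G=0$.

Thus $\cE_i=S^iE\otimes N$, and $\chi(\cE_i)$ is a positive multiple of $(c_1^2-c_2)i^3$ up to $O(i^2)$. The last display then gives $c_1^2=c_2$. Finally $h^1(\cE_i)=h^0(\cE_i)-\chi(\cE_i)=O(i^2)$.
\end{prv}

\subsection{End of the proof of Theorem \ref{pos}}
By Propositions \ref{null} and \ref{euler}, $W$ has no compact curve. So $K$ is ample by Lemma \ref{mmp}. The orbifold K\"ahler--Einstein metric shows that $E$ and its symmetric powers are $K$-semistable.

Suppose that a curve $C\subset\PP(E)$, with ideal $\mathfrak a$, satisfies $\xi\cdot C<0$. Let $\pi:\PP(E)\to V$ be the projection. Then $C_0=\pi(C)$ is a curve. Take a small rational $\varepsilon>0$, a large divisible $k$, and $m=\varepsilon k$.

Relative Serre vanishing on the blow-up of $\mathfrak a$ gives $R^1\pi_*(\mathfrak a^m(k\xi))=0$. The sheaf $\pi_*(\mathfrak a^m(k\xi))$ contains $S^kE(-mC_0)$ and agrees with it off $C_0$. By semistability, $H^2(V,S^kE(N-mC_0))=0$ as soon as $\varepsilon\,C_0\cdot K<K^2/2$ on $V$ and $k$ is large. Hence $H^2(\PP(E),\mathfrak a^m(k\xi+N))=0$. It follows that
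$$h^1(V,S^kE\otimes N)\ge-\chi\big((\cO/\mathfrak a^m)(k\xi+N)\big)=-\binom{m+1}2(k\xi+N)\cdot C+O(m^3).$$
For small $\varepsilon$, the right side is at least a positive multiple of $k^3$. This contradicts Proposition \ref{euler}. So $E$ is nef, and so is $\Omega$. $\Box$

\section{Entire curves}

\subsection{Curves tangent to a foliation}
We use McQuillan's theorem \cite{McQ} in the orbifold form due to Rousseau \cite{Rou}.

\begin{theo}\label{mcq}
Let $Y'$ be a smooth projective surface with a singular holomorphic foliation. Let $D'=\sum(1-1/m_i)D'_i$ have simple normal crossing support, with $K_{Y'}+D'$ big. An entire curve which is tangent to the foliation, and meets each $D'_i$ everywhere with multiplicity $\ge m_i$, is not Zariski dense.
\end{theo}

\begin{coro}\label{dense}
Let $\X=[W/\Gamma]$ be a large orbifold surface with $K$ big, and let $f:\C\to W$ have Zariski dense image in $Y$. Then its tangent lift $f_1:\C\to P$ is Zariski dense.
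\end{coro}

\begin{prv}
Otherwise the closure of $f_1$ is a surface dominating $Y$. Let $Y'$ be a resolution of its moduli space. Then $f$ lifts to $Y'$ and is tangent to the tautological foliation. Let $W'\to Y'$ be the normalized pull-back of $W\to Y$, and $D'$ its branch divisor. By the ramification formula, $K_{Y'}+D'$ is big.

Blowing up, we may assume that $D'$ is supported on a simple normal crossing divisor $R$ and that the foliation has reduced singularities. Only finitely many invariant branches then pass through each double point of $R$. Blowing up further, and replacing $R$ by its total transform, we separate the branches not contained in $R$ from the double points. Now $f$ meets $R$ only at smooth points. Since $f$ lifts to $W'$, its multiplicities along $D'_i$ are divisible by $m_i$. This contradicts Theorem \ref{mcq}.
\end{prv}

\subsection{Jets of order two}
Let $V_1\subset T_P$ be the preimage of $\cO(-\xi)$ under the differential of $P\to\X$. The bundle $\mathcal G=V_1^*(2\xi)$ is an extension
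\begin{equation}\label{ext}
0\to\cO(3\xi)\to\mathcal G\to K\to0 .
\end{equation}
Put $P_2=\PP(\mathcal G)$, with tautological class $u$. The quotient $K$ defines a section $D_2\equiv u-3\xi$, on which $u$ restricts to $K$. The tautological class of $\PP(V_1^*)=P_2$ is $\xi_2=u-2\xi$, so that $3\xi_2\equiv u+2D_2$. A nonconstant curve $f=f_0$ has a second lift $f_2:\C\to P_2$, which is not contained in $D_2$. Write $\xi_1=\xi$.

\begin{lem}\label{ahl}
For $k=1,2$, the class $\xi_k$ is not big on the Zariski closure of $f_k(\C)$.
\end{lem}

\begin{prv}
This is the argument of \cite[\S 7]{Dem2}, which applies to orbifolds. Otherwise there is a nonzero section $\sigma$ of $\cO(m\xi_k)\otimes H^{-1}$ on the closure, with $H$ positive. The derivative $f'_{k-1}$ is a section of $f_k^*\cO(-\xi_k)$. The function $\rho=|\sigma((f'_{k-1})^m)|^{2/m}$ is not identically zero, and the Laplacian of $\log\rho$ is at least $c|f_k'|^2\ge c'\rho$. By the Ahlfors--Schwarz lemma, no such function exists on $\C$.
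\end{prv}

\begin{lem}\label{jets}
Assume that $K$ is ample, $\Omega$ is nef and $c_1^2=c_2$. Then $\xi_2$ is big on $P_2$, and on every irreducible hypersurface $S\neq D_2$ dominating $P$.
\end{lem}

\begin{prv}
It suffices to prove this for $u$, which is nef by (\ref{ext}). We have $\xi^3=c_1^2-c_2=0$ and $(u-K)(u-3\xi)=0$. Therefore $u^3(u-K)=27\xi^3(u-K)=0$. For a divisor $R$ on $P$,
$$u^3\cdot R=(9\xi^2+3\xi K+K^2)\cdot R .$$
If $R$ is effective and nonzero, this is at least $(\xi+K)^2\cdot R$, which is positive because $\xi+K$ is ample. In particular $u^4=u^3\cdot K>0$.

Write $S\equiv d(u-K)+R$. Restricting to $D_2$ shows that $R$ is the class of the effective divisor $S\cap D_2$. So $u^3\cdot S>0$ unless $S$ is disjoint from $D_2$.

In that case $S$ is a finite multisection of the affine bundle $P_2\setminus D_2$. Its fibrewise barycentre splits (\ref{ext}). We obtain a subbundle $\cO(-\xi)\subset T_P$, that is, a regular foliation of codimension $2$ on $P$. Its normal bundle has first Chern class $3\xi-2K$. Bott's vanishing theorem \cite{Bott}, whose Chern--Weil proof is valid on orbifolds, gives $(3\xi-2K)^3=0$. But
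$$(3\xi-2K)^3=-54c_1^2+36c_1^2\neq0 .$$
So this case does not occur.
\end{prv}

\subsection{Proof of Theorem \ref{C}}
Let $f$ be an entire curve with Zariski dense image in $Y$. By Lemma \ref{mmp} we may assume $K$ nef and big. By Corollary \ref{dense}, $f_1$ is Zariski dense in $P$. So $\Omega$ is not big, by Lemma \ref{ahl}, and Theorem \ref{pos} shows that Lemma \ref{jets} applies. The closure of $f_2$ dominates $P$. It is therefore $P_2$, or a hypersurface other than $D_2$. Hence $\xi_2$ is big on it, contradicting Lemma \ref{ahl}. $\Box$

\subsection{Proof of Theorem \ref{A}}
Virtually polycyclic groups are linear. By Yamanoi's theorem \cite{Yam}, it thus suffices to show that $\Gamma$ is virtually polycyclic. We may assume $\Gamma$ infinite. Take $W$ as in Lemma \ref{model}, and divide $\Gamma$ by the finite kernel of its action.

If $\dim W=1$, then $W$ is noncompact and carries a nonconstant entire curve. So $W$ is $\C$ or $\C^*$, and $\Gamma$ is virtually abelian.

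If $\dim W=2$, we may assume $K$ nef, by Lemma \ref{mmp}. There are three cases.

If $K^2>0$, then $\Gamma$ is virtually nilpotent by Theorem \ref{C}.

If $K\equiv0$, then $E$ is semistable of degree $0$ with respect to $L$, by generic semipositivity. Choose a general curve $C\in|tL|$ on $V$, with $t$ large, so that $E|_C$ is semistable. Sections of $S^kE\otimes L^2$ restrict injectively to $C$. Hence $\dim\Lambda_k\le(k+1)(2L\cdot C+1)$, and $\Gamma$ is virtually nilpotent by Proposition \ref{growth}.

If $K^2=0$ and $K\not\equiv0$, abundance gives a fibration of $Y$ over a curve whose general fibre is a Euclidean orbicurve. The image $\Gamma'\subset\Gamma$ of the group of a general fibre of the induced fibration of $X$ is normal, finitely generated and virtually abelian. The quotient $\Gamma/\Gamma'$ has $\Gamma/\Gamma'$-dimension $\le1$, so it is virtually polycyclic by the case already treated. Hence so is $\Gamma$. $\Box$

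\begin{coro}\label{fib}
Let $X$ be a projective manifold with a Zariski dense entire curve. Assume that a smooth birational model of $X$ is fibred over a variety of dimension $\le2$, and that the general fibre has a virtually polycyclic fundamental group. Then $\pi_1(X)$ is virtually abelian.
\end{coro}

\begin{prv}
The image of the group of the fibre is normal in $\pi_1(X)$, and Theorem \ref{A} applies to the quotient. So $\pi_1(X)$ is virtually polycyclic, and \cite{Yam} applies again.
\end{prv}

\subsection{Proof of Theorem \ref{B}}
In view of Theorem \ref{A}, we may assume that $X$ is not of general type. If $\kappa(X)=-\infty$, then $X$ is uniruled, and we apply Corollary \ref{fib} to its rationally connected fibration. If $\kappa(X)$ is $1$ or $2$, we apply it to the Iitaka fibration, whose fibres are curves or surfaces of Kodaira dimension $0$. If $\kappa(X)=0$, then $X$ is special, and special threefolds have virtually abelian fundamental groups \cite{CC}. $\Box$

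\section{Final remarks and open questions}

\subsection{The core}
According to the preprint \cite{OAI}, special manifolds of any dimension have virtually abelian fundamental groups. Granting this, Corollary \ref{fib} proves Campana's conjecture for every projective manifold whose core \cite{Cam2} has dimension at most $2$.

\subsection{The boundary case}
A smooth theta divisor in an abelian threefold has a nef cotangent bundle and satisfies $c_1^2=c_2$. So Chern numbers alone cannot exclude the boundary case in Theorem \ref{pos}.

\begin{ques}
Does this case ever occur when $\Gamma$ is not virtually nilpotent?
\end{ques}

\subsection{Higher Shafarevich dimension}
The use of the Hodge index theorem in Section 3, and the intersection numbers of Lemma \ref{jets}, are specific to surfaces.

\begin{ques}
Does Theorem \ref{C} hold in dimension $3$, if no compact subvariety of positive dimension passes through a very general point of $W$?
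\end{ques}

A positive answer would remove the exception in Theorem \ref{B}.

\begin{thebibliography}{GHX}

\bibitem[Bog]{Bog} F. Bogomolov, {\em Families of curves on a surface of general type}, Dokl. Akad. Nauk SSSR 236 (1977).

\bibitem[BdO]{BdO} F. Bogomolov, B. de Oliveira, {\em Hyperbolicity of nodal hypersurfaces}, J. reine angew. Math. 596 (2006).

\bibitem[Bot]{Bott} R. Bott, {\em On a topological obstruction to integrability}, Proc. Sympos. Pure Math. 16 (1970).

\bibitem[BGT]{BGT} E. Breuillard, B. Green, T. Tao, {\em The structure of approximate groups}, Publ. Math. IH\'ES 116 (2012).

\bibitem[CDY]{CDY} B. Cadorel, Y. Deng, K. Yamanoi, {\em Hyperbolicity and fundamental groups of complex quasi-projective varieties}, arXiv:2212.12225.

\bibitem[Ca1]{Cam1} F. Campana, {\em Remarques sur le rev\^etement universel des vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Soc. Math. France 122 (1994).

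\bibitem[Ca2]{Cam2} F. Campana, {\em Orbifolds, special varieties and classification theory}, Ann. Inst. Fourier 54 (2004).

\bibitem[CC]{CC} F. Campana, B. Claudon, {\em Abelianity conjecture for special compact K\"ahler 3-folds}, Proc. Edinb. Math. Soc. 57 (2014).

\bibitem[CP]{CP} F. Campana, M. P\u aun, {\em Orbifold generic semi-positivity: an application to families of canonically polarized manifolds}, Ann. Inst. Fourier 65 (2015).

\bibitem[De1]{Dem1} J.-P. Demailly, {\em Complex analytic and differential geometry}, online book.

\bibitem[De2]{Dem2} J.-P. Demailly, {\em Algebraic criteria for Kobayashi hyperbolic projective varieties and jet differentials}, Proc. Sympos. Pure Math. 62, Part 2 (1997).

\bibitem[DEG]{DEG} J.-P. Demailly, J. El Goul, {\em Hyperbolicity of generic surfaces of high degree in projective 3-space}, Amer. J. Math. 122 (2000).

\bibitem[Eys]{Eys} P. Eyssidieux, {\em Orbifold K\"ahler groups and the Shafarevich conjecture for Hirzebruch's covering surfaces with equal weights}, arXiv preprint, November 2016.

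\bibitem[GHX]{GHX} B. Guo, L. Hou, S.-Y. Xie, {\em Entire curves on surfaces of general type}, arXiv:2612.24584.

\bibitem[HW]{HW} W. Hu, P. Wu, {\em Projective surfaces with infinite fundamental group and trivial profinite completion}, arXiv:2611.17847.

\bibitem[Ko1]{Kol1} J. Koll\'ar, {\em Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math. 113 (1993).

\bibitem[Ko2]{Kol2} J. Koll\'ar, {\em Singularities of the minimal model program}, Cambridge University Press, 2013.

\bibitem[K+]{FA} J. Koll\'ar et al., {\em Flips and abundance for algebraic threefolds}, Ast\'erisque 211 (1992).

\bibitem[KV]{KV} A. Kresch, A. Vistoli, {\em On coverings of Deligne--Mumford stacks and surjectivity of the Brauer map}, Bull. London Math. Soc. 36 (2004).

\bibitem[McQ]{McQ} M. McQuillan, {\em Diophantine approximations and foliations}, Publ. Math. IH\'ES 87 (1998).

\bibitem[NR]{NR} T. Napier, M. Ramachandran, {\em The $L^2$ $\bar\partial$-method, weak Lefschetz theorems, and the topology of K\"ahler manifolds}, J. Amer. Math. Soc. 11 (1998).

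\bibitem[OAI]{OAI} OpenAI, {\em The abelianity conjecture for special compact K\"ahler manifolds}, preprint, September 2026.

\bibitem[Rou]{Rou} E. Rousseau, {\em Degeneracy of holomorphic maps via orbifolds}, Bull. Soc. Math. France 140 (2012).

\bibitem[Tak]{Tak} S. Takayama, {\em Seshadri constants and a criterion for bigness of pseudo-effective line bundles}, Math. Z. 243 (2003).

\bibitem[Tao]{Tao} T. Tao, {\em Product set estimates for non-commutative groups}, Combinatorica 28 (2008).

\bibitem[Yam]{Yam} K. Yamanoi, {\em On fundamental groups of algebraic varieties and value distribution theory}, Ann. Inst. Fourier 60 (2010).

\end{thebibliography}

\end{document}
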